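\documentclass[11pt]{amsart}
\usepackage{amssymb,mathtools,hyperref}
\usepackage[margin=1.1in]{geometry}

\newcommand{\RR}{\mathbb R}
\newcommand{\EE}{\mathbb E}
\newcommand{\DD}{\mathbf D}
\newcommand{\Bcal}{\mathcal B}
\newcommand{\Fcal}{\mathcal F}
\newcommand{\Gcal}{\mathcal G}
\newcommand{\Hcal}{\mathcal H}
\newcommand{\Jcal}{\mathcal J}
\newcommand{\Lcal}{\mathcal L}
\newcommand{\Vcal}{\mathcal V}
\newcommand{\e}{\varepsilon}
\newcommand{\s}{\sigma}
\newcommand{\Ut}{\tilde U}
\newcommand{\Zt}{\tilde Z}
\newcommand{\Ub}{\bar U}
\newcommand{\Zb}{\bar Z}
\newcommand{\av}[1]{\langle #1\rangle}
\DeclareMathOperator{\TV}{TV}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

\title[Hydrodynamic limit beyond shocks]{Hydrodynamic limit beyond shocks:\\ from an anharmonic chain to BV solutions of the $p$-system}
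\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Yau's relative entropy method derives the Euler equations from a chain of anharmonic oscillators with conservative noise, but only until the first shock. For the isothermal chain of size $N$, compensated compactness shows that the limit points are weak solutions at later times, provided that the noise strength $\s_N$ is much larger than $\sqrt N$. Whether the limit is unique, and whether so much noise is needed, have remained open. We answer both questions for initial profiles of small total variation and convex tension laws. If $\s_N\to\infty$, however slowly, and $\s_N=o(N)$, then at all times the chain is within relative entropy $o(N)$ of the local Gibbs state of the entropy solution of the $p$-system. The proof carries the method of $a$-contraction with shifts, developed for large perturbations of viscous shocks, to the microscopic level. The weight acts on the conditional entropies of single oscillators. The shifts are steered by observing the chain, and each observation costs only the information that it reveals.
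\end{abstract}

\maketitle

\section{Introduction}

The derivation of hyperbolic conservation laws from microscopic dynamics is well understood while the macroscopic solution is smooth. In 1991, Yau \cite{Yau} proposed to estimate the entropy of the microscopic law relative to a local Gibbs state built on that solution. This gives the Euler equations for Hamiltonian systems with conservative noise, see Olla--Varadhan--Yau \cite{OVY} and, for anharmonic chains, Braxmeier-Even--Olla \cite{EO}. The estimate depends on the Lipschitz norm of the solution, and so it ends at the first shock.

\vspace{2mm}
After that time, much less is known. Attractive systems with one conservation law can be treated by coupling, as shown by Rezakhanlou \cite{Rez}; see \cite[Chapter 6]{Seth} for a recent account. For two conservation laws, Fritz--T\'oth \cite{FT} developed a stochastic version of compensated compactness. Fritz \cite{Fritz} and Marchesani--Olla \cite{MO} applied it to an anharmonic chain in contact with a conservative heat bath, and proved that the limit points are weak solutions of the $p$-system. This theory has two limitations. It needs a microscopic viscosity $\s_N\gg\sqrt N$, where $N$ is the scaling parameter. It also does not show that the initial profile determines the limit. The question of uniqueness is left open in these works; it is discussed explicitly in the introduction of \cite{FT}.

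\vspace{2mm}
For partial differential equations, the relative entropy method has meanwhile been extended to shocks by the method of $a$-contraction with shifts \cite{KV16}. Kang--Vasseur \cite{KV21,KVInv} proved that a weighted relative entropy around a suitably shifted viscous shock decreases for perturbations of any size. Such an estimate is invariant under hyperbolic scaling, and hence survives the inviscid limit. Eo--Eun--Kang \cite{EEK} obtained it for the Brenner--Navier--Stokes--Fourier system and deduced the stability of weak Riemann shocks of the full Euler system. Combined with front tracking, the method gives the stability of small BV solutions of $2\times2$ systems, among bounded solutions with strong traces \cite{CKrV} and among inviscid limits of barotropic Navier--Stokes flows \cite{CKV}. We also refer to \cite{CKK} for limits with shocks from the Boltzmann equation.

\vspace{2mm}
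Our starting point is the principle behind \cite{EEK}: a contraction that holds for all perturbations needs no a priori control of the solution near the shock, and allows any ratio between the width of the shock layer and the macroscopic scale. We use it to remove both limitations above for the anharmonic chain. The macroscopic equation is the $p$-system
\begin{equation}\label{psys}
r_t-p_x=0,\qquad p_t-\tau(r)_x=0,
\end{equation}
where $r$ is the stretch, $p$ the momentum and $\tau$ the tension.

\subsection{The anharmonic chain}
Let $V$ be a smooth potential with
\begin{equation}\label{hypV}
0<\inf V''\le\sup V''<\infty .
\end{equation}
We take the temperature equal to one. For $Z\in\RR^2$, the Gibbs measure of one oscillator $\omega=(r,p)$ is
\[
\pi_Z(d\omega)=\exp\big(Z\cdot\omega-V(r)-p^2/2-\eta^*(Z)\big)\,d\omega,
\]
where $\eta^*(Z)$ is the normalization. The Legendre transform of $\eta^*$ is the free energy $\eta(U)=F(r)+p^2/2$, $U=(r,p)$, and the tension is $\tau=F'$. Thus $\pi_Z$ has mean $U$ exactly when $Z=\nabla\eta(U)=(\tau(r),p)$.

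Fix a state $U_*=(r_*,p_*)$. The chain consists of the variables $\omega_x=(r_x,p_x)$, $x\in\{-L,\dots,L\}$. We put
\[
\hat Z_x=(V'(r_x),p_x)\quad\text{for }|x|\le L,\qquad \hat Z_{\pm(L+1)}=\nabla\eta(U_*).
\]
For an $\RR^2$-valued sequence $f=(f^1,f^2)$, let
\[
(\Jcal f)_x=(f^2_x-f^2_{x-1},\,f^1_{x+1}-f^1_x),\qquad (\Delta f)_x=f_{x+1}+f_{x-1}-2f_x .
\]
The dynamics is
\begin{equation}\label{chain}
d\omega_x=(\Jcal\hat Z)_x\,dt+\s(\Delta\hat Z)_x\,dt+\sqrt{2\s}\,(dB_x-dB_{x-1}),
\end{equation}
with independent standard planar Brownian motions $B_{-L-1},\dots,B_L$. The first term is Newton's law. The others form the heat bath of \cite{Fritz,MO}, which conserves length and momentum in the bulk. The two ends are kept in equilibrium at $U_*$. We assume that $\s=\s_N$ and $L=L_N$ satisfy
\begin{equation}\label{scaling}
\s_N\to\infty,\qquad \s_N/N\to0,\qquad L_N/N\to\infty ,
\end{equation}
and we denote the law of $\omega(t)$ by $\mu^N_t$.

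\subsection{Hypothesis on the tension}
We assume that
\begin{equation}\label{hyptau}
\tau\text{ is convex},\qquad \tau''(r_*)>0 .
\end{equation}
By Lemma \ref{lem-tau}, this holds for every $r_*$ whenever $V'$ is convex and not affine. A concave tension is reduced to this case by $\omega\mapsto-\omega$.

Under \eqref{hyptau}, the system \eqref{psys} is strictly hyperbolic and genuinely nonlinear near $U_*$. It has the strictly convex entropy $\eta$, with flux $q(U)=-p\,\tau(r)$. If $U^0-U_*$ is integrable and has small total variation, then \eqref{psys} has a global \emph{entropy solution} $U$, given by the standard semigroup \cite{Bressan}. We will use the uniqueness theorem of Bressan--Guerra \cite{BG} in the following form.

\begin{quote}
(U) Let $\psi-U_*$ be Lipschitz from $[0,T]$ to $L^1(\RR)$, with $\sup_t\TV\psi(t)$ sufficiently small and $\psi(0)=U^0$. If $\psi$ is a weak solution of \eqref{psys} and $\eta(\psi)_t+q(\psi)_x\le0$, then $\psi=U$.
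\end{quote}

\subsection{Main results}
We write $H(\mu|\nu)=\int\log(d\mu/d\nu)\,d\mu$. The local Gibbs state of a sequence $\Ub=(\Ub_x)$ is $\nu[\Ub]=\bigotimes_x\pi_{\nabla\eta(\Ub_x)}$. For a function $U$ on $\RR$, we let $\nu^N[U]$ be the local Gibbs state of its averages over the cells $[x/N,(x+1)/N)$.

\begin{theorem}\label{thm-hydro}
Assume \eqref{hypV} and \eqref{hyptau}. There exists $\e_0>0$, depending only on $V$ and $U_*$, such that the following holds for all sequences satisfying \eqref{scaling}. Let $U^0$ be equal to $U_*$ outside a bounded interval, with $\TV U^0\le\e_0$, and let $U$ be the entropy solution of \eqref{psys} with datum $U^0$. If $H(\mu^N_0|\nu^N[U^0])=o(N)$, then
\begin{equation}\label{conclusion}
\lim_{N\to\infty}\frac1N H\big(\mu^N_{Nt}\,\big|\,\nu^N[U(t)]\big)=0\qquad\text{for every }t\ge0 .
\end{equation}
In particular, for every $t\ge 0$ and $\varphi\in C_c(\RR)$,
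\[
\frac1N\sum_x\varphi\Big(\frac xN\Big)\,\omega_x(Nt)\longrightarrow\int_\RR\varphi(x)\,U(t,x)\,dx\qquad\text{in mean square.}
\]
\end{theorem}

\begin{remark}
(1) The solution may contain infinitely many shocks, and these may form and interact. We know of no earlier identification of the limit of \eqref{chain} in the presence of a shock, for any choice of $\s_N=o(N)$.\\
(2) Since $\s_N$ may diverge arbitrarily slowly, the limit $N\to\infty$ can be taken first, with the microscopic dynamics fixed. For initial laws as in the theorem,
\[
\lim_{\s\to\infty}\limsup_{N\to\infty}\frac1N H\big(\mu^N_{Nt}\,\big|\,\nu^N[U(t)]\big)=0 .
\]
Indeed, otherwise \eqref{conclusion} would fail along some $\s_k\to\infty$ and $N_k\ge k\s_k$.\\
(3) We do not prove exact convergence for a fixed $\s$. Data of large variation, and the chain with energy conserving noise of \cite{EO}, are not covered either.
\end{remark}

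Theorem \ref{thm-hydro} follows from a contraction estimate in which the initial law is arbitrary. The reference profile in this estimate is random, because its shocks are shifted according to the state of the chain. For a law $\mu$ and a profile $\Ub$, define
\begin{equation}\label{score}
g_x=\nabla_{\omega_x}\log\frac{d\mu}{d\nu[\Ub]},\quad g_{\pm(L+1)}=0,\quad D_x=\int|g_{x+1}-g_x|^2d\mu,\quad \DD(\mu|\Ub)=\sum_{x=-L-1}^LD_x .
\end{equation}

\begin{theorem}\label{thm-main}
Let $V$, $U^0$, $\s_N$ and $L_N$ be as in Theorem \ref{thm-hydro}, and let $T>0$. There is a constant $C$ such that the following holds for every $\delta\in(0,1)$, all $N\ge N_0(\delta)$, and every initial law with $H(\mu^N_0|\nu^N[U^0])<\infty$.

There are a filtration $(\Fcal_t)_{t\le NT}$ and an adapted profile $\Ub(t)$ with the properties below. The filtration is generated by at most $\delta N$ successive binary observations of the current configuration. The time and the nature of each observation are determined by the outcomes of the earlier ones.
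\begin{enumerate}
\item The function $\psi(t,x)=\Ub_{\lfloor Nx\rfloor}(Nt)$ equals $U_*$ for $|x|\ge C$, and
\[
\TV\psi(t)\le C_0\e_0,\qquad \|\psi(t)-\psi(t')\|_{L^1}\le C|t-t'|+\delta,\qquad \|\psi(0)-U^0\|_{L^2}^2\le\delta,
\]
where $C_0$ depends only on $V$ and $U_*$.
\item If $\mu_t$ denotes the conditional law of $\omega(t)$ given $\Fcal_t$, then for all $t\le NT$,
\begin{equation}\label{contraction}
\EE\,H\big(\mu_t\big|\nu[\Ub(t)]\big)+\s\,\EE\int_0^t\DD(\mu_{t'}|\Ub(t'))\,dt'\le C\,H\big(\mu_0^N\big|\nu^N[U^0]\big)+C\delta N .
\end{equation}
\end{enumerate}
\end{theorem}

Replacing $p$ by $p-p_*$, $r$ by $r-r_*$, and $V$ by $V(r_*+\cdot)$ minus an affine function, we assume from now on that $U_*=0$, $\eta(0)=0$ and $\nabla\eta(0)=0$.

\section{Ideas of the proof}

On the space and time scale $\s$, the chain resembles the viscous system
\begin{equation}\label{visc}
U_t=JZ_\xi+Z_{\xi\xi},\qquad Z=\nabla\eta(U),\qquad J=\begin{pmatrix}0&1\\1&0\end{pmatrix}.
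\end{equation}
One could try to apply a contraction estimate for \eqref{visc} to averages over blocks of length $\ell\ll\s$. However, It\^o's formula then produces an error $\s/\ell^3$ per site and unit time. Over $N$ sites, this is negligible only if $\s\gg\sqrt N$. We therefore keep the microscopic entropy, and use block averages only in a bounded number of layers of width $O(\s)$. The error becomes $\s^2/\ell^3$, which does not involve $N$.

\subsection{Weighted microscopic entropy}
The relative entropy is the sum of the conditional entropies $h_x\ge0$ of one oscillator given those on its right. We use $\sum_xa_xh_x$ as the weighted entropy. Summation by parts turns it into a combination of entropies of marginals. Entropies of marginals were used by Kosygina, Jensen and Varadhan for exclusion processes \cite{Kos,Var}. For the chain, their fluxes can be identified by integration by parts (Lemmas \ref{lem-evol} and \ref{lem-loc}). The coefficients $a_x-a_{x-1}$ have both signs, and this costs a small fraction of the dissipation. As in \cite{EEK}, where only part of the diffusion can be used, the loss is covered by the margin in a nonlinear Poincar\'e inequality.

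\subsection{Shifts by observation}
A shift must follow the random position of a shock, whereas the entropy is a functional of the law. We show that two possible velocities for each shock are enough, and that the choice between them need only be renewed at time intervals of length $K=\sqrt\s$. We then condition on the choice. This raises the expected entropy by at most $\log2$, an accounting familiar from the thermodynamics of feedback control \cite{SU}. The total cost is $O(N/K)=o(N)$.

\subsection{Front tracking with layers}
The reference profile is a front tracking approximation with shifted shocks, and the weight decreases at interactions thanks to Glimm's potential. This scheme comes from \cite{CKrV,CKV}. Here the spins are unbounded, and the fronts have a positive width. We let two fronts interact before their layers meet, and we show that the number of interactions is at most a power of $\log(N/\s)$.

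\subsection{Identification of the limit}
The shifted profile solves no equation. However, its total variation is small, and it stays close to the chain. Its limit therefore inherits the conservation laws and a local entropy inequality from the chain, and (U) applies.

\section{Preliminaries}

For a given law $\mu$, we write $\av f=\int f\,d\mu$ and $\|f\|=\av{|f|^2}^{1/2}$. For a profile $\Ub$, we put $\Zb_x=\nabla\eta(\Ub_x)$ and $\zeta_x=\hat Z_x-\Zb_x$.

\subsection{Estimates on the Gibbs measures}
We recall some standard consequences of \eqref{hypV}, see \cite{BGL}. The variance of $r$ under $\pi_Z$ lies between $1/\sup V''$ and $1/\inf V''$. So $\tau$ is smooth, $\inf V''\le\tau'\le\sup V''$, and
\[
\eta(U|U')\coloneqq\eta(U)-\eta(U')-\nabla\eta(U')\cdot(U-U')
\]
is comparable to $|U-U'|^2$ on all of $\RR^2\times\RR^2$. Let $m$ be a probability measure on $\RR^2$ with mean $\bar m$, and let $Z=\nabla\eta(U)$. The Bakry--\'Emery criterion and the entropy inequality give, uniformly in $Z$,
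\begin{equation}\label{lsi}
\begin{gathered}
H(m|\pi_Z)\le C\int\Big|\nabla\log\frac{dm}{d\pi_Z}\Big|^2dm,\\
|\bar m-U|^2\le CH(m|\pi_Z),\qquad \int|\omega-U|^2dm\le C+CH(m|\pi_Z).
\end{gathered}
\end{equation}
For $Z'=\nabla\eta(U')$, we have the identity
\begin{equation}\label{change}
H(m|\pi_{Z'})=H(m|\pi_Z)+\eta(U|U')+(Z-Z')\cdot(\bar m-U).
\end{equation}
The same identity for product measures yields
\begin{equation}\label{triangle}
H(\mu|\nu[\Ub'])\le2H(\mu|\nu[\Ub])+C\sum_x|\Ub_x-\Ub_x'|^2 .
\end{equation}
Under $\nu[\Ub]$, the variables $\omega_x-\Ub_x$ and $\zeta_x$ are centered, uniformly sub-Gaussian, and independent for different $x$. Hence, for real numbers $c_x$,
\begin{equation}\label{conc}
\Big\|\sum_xc_x(\omega_x-\Ub_x)\Big\|^2+\Big\|\sum_xc_x\zeta_x\Big\|^2\le C\big(1+H(\mu|\nu[\Ub])\big)\sum_xc_x^2 .
\end{equation}

\begin{lemma}\label{lem-tau}
If $V'$ is convex and not affine, then $\tau''>0$ on $\RR$.
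\end{lemma}
\begin{proof}
Let $\tilde r$ be the centered stretch under $\pi_Z$, with moments $k_2$ and $k_3$. Then $\tau''=-k_3/k_2^3$. The polynomial $P=\tilde r^2-(k_3/k_2)\tilde r-k_2$ has two real roots and is orthogonal to affine functions. Subtracting from $V'$ its affine interpolant at these roots, we see that $\int V'P\,d\pi_Z>0$. Integration by parts gives $\int V'P\,d\pi_Z=\int P'\,d\pi_Z=-k_3/k_2$.
\end{proof}

\subsection{Evolution of the entropy of a marginal}
For an interval of sites $\Lambda$, let $H_\Lambda$ be the relative entropy between the marginals of $\mu$ and $\nu[\Ub]$ on $\Lambda$. Integration by parts gives, for smooth Lipschitz functions $G$,
\begin{equation}\label{ibp}
\av{G\,(\zeta_x-g_x)}=\av{\nabla_{\omega_x}G}.
\end{equation}
In particular, $g_x$ and $\zeta_x$ have the same conditional expectation given any set of sites that does not contain $x$.

\begin{lemma}\label{lem-evol}
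Let $\mu_t$ evolve by \eqref{chain} from a law of finite relative entropy. Let $\Ub(t)$ be a deterministic $C^1$ profile, with $\Zb_{\pm(L+1)}=0$. For $\Lambda=[x_1,x_2]$, put $g^\Lambda_x=\av{g_x\,|\,\omega_\Lambda}$. Then $H_\Lambda$ is absolutely continuous, and
\begin{align*}
\frac{d}{dt}H_\Lambda={}&\sum_{x\in\Lambda}\Lcal_x-\av{g^2_{x_1-1}\,g^{\Lambda,1}_{x_1}}+\av{g^1_{x_2+1}\,g^{\Lambda,2}_{x_2}}-\s\sum_{x_1\le x<x_2}\|g^\Lambda_{x+1}-g^\Lambda_x\|^2\\
&-\s\av{(g_{x_1}-g_{x_1-1})\cdot g^\Lambda_{x_1}}+\s\av{(g_{x_2+1}-g_{x_2})\cdot g^\Lambda_{x_2}},
\end{align*}
where the superscripts $1,2$ on $g$ denote components, and
\[
\Lcal_x=(\Jcal\Zb+\s\Delta\Zb)_x\cdot\av{\zeta_x}-\partial_t\Zb_x\cdot\av{\omega_x-\Ub_x}.
\]
\end{lemma}
\begin{proof}
See Appendix \ref{app-evol}.
\end{proof}

\subsection{Local equilibrium}
Let $\Gcal_x$ be the $\s$-field generated by $\omega_x,\dots,\omega_L$. We set
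\[
h_x=H_{[x,L]}-H_{[x+1,L]},\qquad \bar g_x=\av{g_x\,|\,\Gcal_x}.
\]
If $m_x$ is the conditional law of $\omega_x$ given $\Gcal_{x+1}$, then
\[
h_x=\av{H(m_x|\pi_{\Zb_x})}\ge0,\qquad \bar g_x=\nabla_{\omega_x}\log(dm_x/d\pi_{\Zb_x}).
\]
Let $\ell=\lfloor\s^{3/4}\rfloor$. Fix weights $\rho_k\ge0$, supported in $1\le k\le\ell$ and of sum one, whose differences of order $i=0,1,2$ are $O(\ell^{-1-i})$. Define
\[
z_x=\sum_k\rho_k\zeta_{x+k},\qquad U_x=\nabla\eta^*(\Zb_x+z_x),\qquad u_x=\sum_k\rho_k\omega_{x+k},
\]
and
\[
e_x^2=\frac1\ell+\ell\sum_{|x'-x|\le3\ell}D_{x'} .
\]

\begin{lemma}\label{lem-loc}
Assume that $\mu$ has finite Fisher information relative to $\nu[\Ub]$, and that $|x|\le L-4\ell$. With $C$ depending only on $V$,
\begin{align}
&\|z_{x+1}-z_x\|\le\Big(\sum_k\rho_kD_{x+k}\Big)^{1/2}+C\ell^{-3/2}\le\frac{Ce_x}{\ell},\qquad\|(\Delta z)_x\|\le\frac{Ce_x}{\ell^2},\label{loc1}\\
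&\|\bar g_x-z_x\|\le Ce_x,\qquad \|\av{g_x\,|\,\omega_{[-L,x]}}\|\le\|z_x\|+Ce_x,\label{loc2}\\
&|h_x-\av{\eta(U_x|\Ub_x)}|\le Ce_x(e_x+\|z_x\|),\qquad|\av{\zeta_x-z_x}|+|\av{\omega_x-U_x}|\le Ce_x,\label{loc3}\\
&\|u_x-U_x\|\le Ce_x+C\max_{1\le k\le\ell}|\Zb_{x+k}-\Zb_x| .\label{loc4}
\end{align}
\end{lemma}
\begin{proof}
Apply \eqref{ibp} to the components of $S=\sum c_x\zeta_x$. Since $V''$ is bounded, we get $\|S\|^2\le\|S\|\,\|\sum c_xg_x\|+C\sum c_x^2$. Therefore
\begin{equation}\label{basic}
\Big\|\sum c_x\zeta_x\Big\|\le\Big\|\sum c_xg_x\Big\|+C\Big(\sum c_x^2\Big)^{1/2}.
\end{equation}
This and the Cauchy--Schwarz inequality give \eqref{loc1}.

\smallskip\noindent\textbf{Proof of \eqref{loc2}:}
We have $\|g_x-\sum_k\rho_kg_{x\pm k}\|\le Ce_x$. So \eqref{basic} shows that $z_x^-=\sum_k\rho_k\zeta_{x-k}$ satisfies $\|z_x^--z_x\|\le Ce_x$. Since $z_x$ is $\Gcal_{x+1}$-measurable, the remark after \eqref{ibp} gives
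\[
\bar g_x-z_x=\Big\langle g_x-\sum_k\rho_kg_{x-k}+z_x^--z_x\,\Big|\,\Gcal_x\Big\rangle,
\]
which proves the first bound. For the second one, note that $\sum_k\rho_kg_{x+k}$ and $z_x$ have the same conditional expectation given $\omega_{[-L,x]}$.

\smallskip\noindent\textbf{Proof of \eqref{loc3}:}
The logarithmic gradient of $dm_x/d\pi_{\Zb_x+z_x}$ is $\bar g_x-z_x$. Thus \eqref{lsi} and \eqref{loc2} imply
\begin{equation}\label{onesite}
\av{H(m_x|\pi_{\Zb_x+z_x})}+\|\bar m_x-U_x\|^2\le Ce_x^2,\qquad\|\omega_x-\bar m_x\|^2\le C(1+e_x^2).
\end{equation}
Now use \eqref{change}, together with $\av{\omega_x}=\av{\bar m_x}$ and $\av{\zeta_x}=\av{\bar g_x}$.

\smallskip\noindent\textbf{Proof of \eqref{loc4}:}
So far we have used only the $D_{x'}$ with $|x'-x|\le\ell+1$. Hence \eqref{loc1} and \eqref{onesite} hold at the sites $x+k$, $k\le\ell$, with $e_x$ on the right. The variables $\omega_{x+k}-\bar m_{x+k}$ are orthogonal, so their $\rho$-average has squared norm at most $C(1+e_x^2)/\ell\le Ce_x^2$. Moreover, $\|\bar m_{x+k}-U_{x+k}\|+\|z_{x+k}-z_x\|\le Ce_x$. Since $\nabla\eta^*$ is Lipschitz, \eqref{loc4} follows.
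\end{proof}

\section{Proof of Theorem \ref{thm-main}}

\subsection{Fronts and layers}
A \emph{front} of the family $i\in\{1,2\}$ is a pair of states $U_-,U_+$ near $0$ that are joined by an admissible $i$-shock or by an $i$-rarefaction. We write $[f]=f_+-f_-$, and we define the strength of the front as $\alpha=-[p]$. Since $\tau''>0$ near $0$, shocks have $\alpha<0$ and rarefactions have $\alpha>0$. A front with $\alpha=0$ is counted as a rarefaction. In both cases we put
\[
s=-[\tau]/[p].
\]
For a shock, this is the Rankine--Hugoniot speed. For a rarefaction, it is the characteristic speed $(-1)^i\sqrt{\tau'(\hat r)}$ at some $\hat r$ between $r_-$ and $r_+$; this also defines $s$ when $\alpha=0$. So $(-1)^is\ge2c_0$, where $c_0=\frac12\inf\sqrt{\tau'}$.

A \emph{layer} for the front is a smooth curve $\Zt(\xi)$ from $\nabla\eta(U_-)$ to $\nabla\eta(U_+)$, together with a positive weight $a(\xi)$. For a perturbation $z=(z^1,z^2)(\xi)$, we write
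\[
\Ut=\nabla\eta^*(\Zt),\qquad U=\nabla\eta^*(\Zt+z).
\]
Given a small constant $\theta>0$, we define
\begin{equation}\label{YB}
\begin{aligned}
Y&=\int\Big(-a'\eta(U|\Ut)+a\Zt'\cdot(U-\Ut)\Big)d\xi,\\
\Bcal&=sY+\int\Big(-a'z^1z^2+a(J\Zt'+\Zt'')\cdot z+\frac{|a'|^2}{\theta}|z|^2-(1-\theta)|z'|^2\Big)d\xi .
\end{aligned}
\end{equation}
We will see that $\Bcal+vY$ bounds the production of weighted entropy in a layer that moves with velocity $s+v$.

\subsection{Main proposition}
The following deterministic estimate is proved in Section \ref{sec-prop}. It puts no restriction on the size of $z$.

\begin{proposition}\label{prop-main}
There exist $\theta\in(0,1/4)$, $M>c_0$, $C>0$ and a neighborhood of $0$ with the following property. Put $\Vcal_1=\{c_0,-M\}$ and $\Vcal_2=\{-c_0,M\}$. For every $\kappa>0$ there are $R\ge3$ and $\kappa'>0$ such that each front in this neighborhood has a curve $\Zt$ that is constant on either side of $[-R+1,R-1]$ and satisfies the following.
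\begin{enumerate}
\item If the front is an $i$-shock, there is a smooth monotone function $y:\RR\to[0,1]$ with $y=0$ for $(-1)^i\xi\le-R+1$ and $y=1$ for $(-1)^i\xi\ge R-1$. For $a=a_0+|\alpha|y/\theta$, with any $a_0\in[1,1+\theta]$, and for all $z\in H^1(-R,R)$,
\begin{equation}\label{shockest}
\Bcal+\min_{v\in\Vcal_i}vY\le\kappa-\kappa'|\alpha|\int_{-R}^R|z|^2d\xi .
\end{equation}
\item If the front is a rarefaction and $a\in[1,1+\theta]$ is constant, then $\Bcal\le C\alpha^2$ for all $z\in H^1(-R,R)$.
\end{enumerate}
Here the integrals in \eqref{YB} are taken over $(-R,R)$. The total variations and the first three derivatives of $\Zt$ and $a$ are bounded by $C|\alpha|$.
\end{proposition}

In the rest of this section, $C$ is independent of $\delta$ and $N$, while $C'$ may depend on $\delta$. No constant depends on the initial law.

\subsection{Construction of the profile and the shifts}\label{sec-ft}
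We first describe the states, then the positions, and finally the velocities.

\smallskip\noindent\emph{States.}
Choose a compactly supported step function, with variation at most $\e_0$, whose squared $L^2$ distance to $U^0$ is at most $\delta/2$. Solve the Riemann problem at each jump, and divide each rarefaction into fronts of strength at most $\delta$. When two adjacent fronts of strengths $\alpha,\beta$ collide, solve the Riemann problem between the outer states. An outgoing rarefaction of strength $\alpha'>2\delta$ is \emph{split} into $\lceil\alpha'/\delta\rceil$ fronts of equal strength. Every other outgoing wave, even of strength zero, becomes a single front.

With the velocities defined below, $1$-fronts move to the left, $2$-fronts move to the right, and adjacent rarefaction fronts of one family do not get closer. So only pairs that are approaching in Glimm's sense can collide. Let $Q$ be the sum of $|\alpha\beta|$ over all approaching pairs. For small $\e_0$, the usual interaction estimates \cite[Chapter 7]{Bressan}, which do not involve the velocities, show that the total strength stays below $C\e_0$ and that at each collision
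\begin{equation}\label{glimm}
\sum_{i=1,2}|\alpha_i^{\rm out}-\alpha_i^{\rm in}|\le C_1|\alpha\beta|,\qquad Q^{\rm out}-Q^{\rm in}\le-\tfrac12|\alpha\beta| .
\end{equation}
Here $\alpha_i^{\rm in}$ and $\alpha_i^{\rm out}$ are the sums of the signed incoming and outgoing strengths in the family $i$.

The sum of $(\alpha-\delta)_+$ over all fronts is initially zero, and a collision raises it by at most $C_1|\alpha\beta|$. A splitting lowers it by $\alpha'-\delta$ and adds at most $2(\alpha'-\delta)/\delta$ fronts. Hence the number of fronts and the number of splittings are bounded by some $n\ge2$ that depends only on $\delta$ and $U^0$. All rarefaction fronts have strength at most $2\delta$. We now apply Proposition \ref{prop-main} with $\kappa=\delta/n$, which fixes $R$, $\kappa'$ and the layers.

\smallskip\noindent\emph{Positions.}
Put
\[
j_*=\lceil(N/\s)^{1/4}\rceil,\qquad b_0=3R\s n^n(j_*+1).
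\]
We keep track of a threshold $b$, which starts at $b_0$. The fronts issued from a jump at the macroscopic point $x$ are placed next to $Nx$, at mutual distance $2b_0=o(N)$. Two adjacent fronts, located at $X_l<X_r$, \emph{collide} when $X_r-X_l$ reaches $b$. If several pairs do so at once, only the leftmost pair collides. The outgoing fronts are placed in their natural order and equally spaced, with the first at $X_l-2R\s$ and the last at $X_r+2R\s$. We then replace $b$ by $b-3R\s$ if there was no splitting, and by $b/n-3R\s$ otherwise.

After a collision, every gap exceeds the new threshold by at least $R\s$. During the first $j_*$ collisions we have $b\ge3R\s$, so that the intervals $|x-X_\alpha|\le R\s$ around the fronts are disjoint. Here and below, $\alpha$ also serves as the label of a front.

\smallskip\noindent\emph{Profile and weight.}
Write $\xi_\alpha=(x-X_\alpha(t))/\s$. Consider the function of $x\in\RR$ that equals $\Zt_\alpha(\xi_\alpha)$ for $|\xi_\alpha|\le R$ and is constant on the intervals outside the layers. Let $\Zb_x(t)$ be its average over $[x,x+1]$, and let $\Ub_x=\nabla\eta^*(\Zb_x)$. If $j$ collisions have occurred, we define
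\begin{equation}\label{weight}
a_x(t)=1+\frac\theta4\Big(1-\frac j{j_*}\Big)+\frac1\theta\Big(2C_1Q(t)+\sum_{\text{shocks}}|\alpha|\,y_\alpha(\xi_\alpha)\Big).
\end{equation}
For small $\e_0$, we have
\begin{equation}\label{abound}
1\le a_x\le1+\theta,\qquad\sum_x|a_x-a_{x-1}|\le\theta/4 .
\end{equation}
In each layer, the weight has the form required in Proposition \ref{prop-main}.

\smallskip\noindent\emph{Velocities.}
Let $K=\sqrt\s$ and $t_0=0$. Let $t_{k+1}$ be the earlier of $t_k+K$ and the first collision time after $t_k$. A rarefaction front moves with velocity $s$. For an $i$-shock, let $\hat Y_\alpha$ be the functional $Y$ of its layer at time $t_k$, after any collision has been resolved, with $U$ replaced by the observed block field $u_{\lfloor x\rfloor}(t_k)$. On $(t_k,t_{k+1})$ we set
\begin{equation}\label{shift}
\dot X_\alpha=s_\alpha+v_\alpha,\qquad\text{where $v_\alpha\in\Vcal_i$ minimizes }v\hat Y_\alpha,
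\end{equation}
with a fixed rule in case of a tie. Thus every $i$-front satisfies $c_0\le(-1)^i\dot X_\alpha\le C$. The filtration $\Fcal_t$ is generated by the choices $v_\alpha$ made up to time $t$.

\begin{lemma}\label{lem-count}
For large $N$ and any choices of the $v_\alpha$, there are fewer than $j_*$ collisions in $[0,NT]$.
\end{lemma}
\begin{proof}
See Appendix \ref{app-count}.
\end{proof}

The construction is therefore defined on $[0,NT]$. It uses at most $n(NT/K+j_*+1)=o(N)$ binary observations. The fronts remain in $|x|\le CN$, far from the ends of the chain. Each collision changes the profile on at most $Cb_0$ sites, and $j_*b_0=o(N)$. This proves part (1) of Theorem \ref{thm-main}.

\subsection{Evolution between two observations}
For the conditional law $\mu_t$ and the profile $\Ub(t)$, we define the weighted relative entropy
\[
\Hcal(t)=\sum_xa_x(t)h_x(t).
\]
By \eqref{abound}, it lies between $H(\mu_t|\nu[\Ub(t)])$ and twice this quantity. Given $\Fcal_{t_k}$, the time $t_{k+1}$ is deterministic, and so are $a$ and $\Ub$ on $[t_k,t_{k+1})$. By the Markov property, $\mu_t$ evolves by \eqref{chain} on this interval. In the next proof, $\av\cdot$ is the expectation given $\Fcal_{t_k}$.

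\begin{lemma}\label{lem-step}
For large $N$ and $t_k\le t<t_{k+1}$,
\[
\Hcal(t)+\frac\theta8\int_{t_k}^t\s\DD\,dt'\le\Hcal(t_k)+C\delta(t-t_k).
\]
\end{lemma}
\begin{proof}
\emph{Step 1: The microscopic inequality.}
With $A_x=a_x-a_{x-1}$, we have
\[
\Hcal=a_{-L}H_{[-L,L]}+\sum_{x>-L}A_xH_{[x,L]} .
\]
We apply Lemma \ref{lem-evol} to each term, recalling that $g_{\pm(L+1)}=0$. The derivative of $H_{[-L,L]}$ is $\sum_x\Lcal_x-\s\DD$. The derivative of $H_{[x,L]}$ is
\[
\sum_{x'\ge x}\Lcal_{x'}-\av{g^2_{x-1}\bar g^1_x}-\s\av{(g_x-g_{x-1})\cdot\bar g_x}-\s\DD_x ,
\]
where $0\le\DD_x\le\DD$ by Jensen's inequality. Using \eqref{abound} and Young's inequality, we obtain
\begin{equation}\label{micro}
\frac{d\Hcal}{dt}\le\sum_x\Big(\partial_ta_x\,h_x+a_x\Lcal_x-A_x\av{g^2_{x-1}\bar g_x^1}+\frac\s\theta A_x^2\|\bar g_x\|^2\Big)-\Big(1-\frac\theta2\Big)\s\DD .
\end{equation}
The summand vanishes outside the layers. Let $S_\alpha$ be its sum over the layer of $\alpha$.

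\smallskip\noindent\emph{Step 2: Passage to the block field.}
Let $I$ be the set of sites within distance $(R+1)\s$ of some $X_\alpha(t_k)$. Since $K\ll\s$, it contains all the layers until time $t_{k+1}$. As $|I|\le C'\s$, we have
\begin{equation}\label{E}
E^2\coloneqq\s^{-1/2}+\frac1\s\sum_{x\in I}e_x^2\le C'\s^{-1/2}(1+\s\DD).
\end{equation}
Interpolate $z_x$ linearly, and view it as a function of $\xi_\alpha\in(-R,R)$. Let $Y_\alpha$ and $\Bcal_\alpha$ be the corresponding random values of \eqref{YB}, and put $P_\alpha^2=\av{\int_{-R}^R|z|^2d\xi_\alpha}$. The layers are disjoint and $\s^2\ell^{-3}\le C\s^{-1/4}$. So \eqref{loc1} gives
\begin{equation}\label{grad}
\sum_\alpha\Big\langle\int_{-R}^R|z'|^2d\xi_\alpha\Big\rangle\le\s\sum_{x\in I}\|z_{x+1}-z_x\|^2\le\Big(1+\frac\theta8\Big)\s\DD+C'\s^{-1/4}.
\end{equation}
In a layer, up to errors $O(|\alpha|/\s)$,
\[
\s\partial_ta_x=-\dot X_\alpha a',\quad\s A_x=a',\quad\s\partial_t\Zb_x=-\dot X_\alpha\Zt',\quad\s(\Jcal\Zb+\s\Delta\Zb)_x=J\Zt'+\Zt''.
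\]
By \eqref{loc2} and $\|g_x-g_{x-1}\|\le e_x$, we also have
\[
|\av{g_{x-1}^2\bar g_x^1}-\av{z_x^1z_x^2}|+\big|\|\bar g_x\|^2-\|z_x\|^2\big|\le Ce_x(e_x+\|z_x\|).
\]
We treat $h_x$ and $\Lcal_x$ by \eqref{loc3}, and we replace sums by integrals by means of \eqref{loc1}. Setting $v_\alpha=0$ for rarefactions, we find
\begin{equation}\label{Salpha}
S_\alpha\le\Big\langle\Bcal_\alpha+v_\alpha Y_\alpha+(1-\theta)\int_{-R}^R|z'|^2d\xi_\alpha\Big\rangle+\mathrm{Err}_\alpha,
\end{equation}
where, for a shock,
\begin{equation}\label{errs}
\mathrm{Err}_\alpha\le C'|\alpha|\big(E(1+E+P_\alpha)+P_\alpha^2/\s\big).
\end{equation}

For a rarefaction, we need a bound without $P_\alpha$. In this case the weight is constant in the layer, and only $\Lcal_x$ contributes. Since $\Zb_x$ is a cell average, the coefficient $\partial_t\Zb_x$ is exactly the integral of $-s\Zt'/\s$ over the cell. The coefficients $(\Jcal\Zb+\s\Delta\Zb)_x$ differ from the cell integrals of $(J\Zt'+\Zt'')/\s$ by $O(\s^{-2})$. These differences sum to zero, because both totals equal $J[\Zt]$. They therefore contribute at most $C'\s^{-1}\av{\operatorname{osc}z}\le C'E$, where the oscillation over the layer is bounded by \eqref{loc1}. The remaining replacements involve only Lipschitz functions. Hence $\mathrm{Err}_\alpha\le C'E$ for a rarefaction.

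\smallskip\noindent\emph{Step 3: The delay in the observation.}
By \eqref{chain}, the drift of $u_x$ is $(\Jcal z+\s\Delta z)_x+O(1/\s)$. By \eqref{loc1}, its norm is at most $Ce_x/K+C/\s$. Over a time $K$, the martingale part of $u_x$ has variance at most $C\s K\ell^{-3}\le C\s^{-3/4}$. Define
\[
d_\alpha(t)^2=\Big\langle\int_{-R}^R|u_{\lfloor x\rfloor}(t_k)-U(t,\xi_\alpha)|^2d\xi_\alpha\Big\rangle .
\]
Together with \eqref{loc4}, these bounds give $d_\alpha(t)^2\le C'E(t)^2+C'K^{-1}\int_{t_k}^tE^2dt'$. Consequently,
\begin{equation}\label{delay}
\int_{t_k}^td_\alpha^2\,dt'\le C'\int_{t_k}^tE^2\,dt' .
\end{equation}
Since time $t_k$, the layer has moved by $O(\s^{-1/2})$ in the variable $\xi$. The integrand of $Y$ vanishes for $|\xi|\ge R-1$ and has quadratic growth. So \eqref{shift} implies
\begin{equation}\label{erry}
\begin{aligned}
\Big\langle v_\alpha Y_\alpha-\min_{v\in\Vcal_i}vY_\alpha\Big\rangle&\le2M\av{|Y_\alpha-\hat Y_\alpha|}\\
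&\le C'|\alpha|\big(d_\alpha(1+d_\alpha+P_\alpha)+\s^{-1/2}(1+P_\alpha^2)\big).
\end{aligned}
\end{equation}

\smallskip\noindent\emph{Step 4: Conclusion.}
For large $N$, the right-hand sides of \eqref{errs} and \eqref{erry} add up to at most
\[
\kappa+\kappa'|\alpha|P_\alpha^2+C'(E^2+d_\alpha^2).
\]
The term in $P_\alpha^2$ is absorbed by \eqref{shockest}. For the rarefactions, we use $\sum\alpha^2\le C\delta$ and $C'E\le\kappa+C'E^2$. Since $n\kappa=\delta$, it follows from \eqref{micro}, \eqref{grad} and \eqref{Salpha} that
\[
\frac{d\Hcal}{dt}\le-\frac\theta4\s\DD+C\delta+C'\Big(E^2+\sum_{\text{shocks}}d_\alpha^2\Big).
\]
We integrate in time, and use \eqref{delay} and \eqref{E}.
\end{proof}

\subsection{Proof of Theorem \ref{thm-main} from Proposition \ref{prop-main}}
It remains to estimate the jumps of $\Hcal$ at the times $t_k$. At such a time we first resolve the collision, if there is one, and then make the observations.

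\smallskip\noindent\emph{Collisions.}
The function $y$ of an outgoing $2$-shock vanishes for $x\le X_r+R\s$. For larger $x$, the functions $y$ of the incoming $2$-shocks equal one. The symmetric statement holds for $1$-shocks. By \eqref{glimm}, the sum over shocks in \eqref{weight} thus increases by at most $C_1|\alpha\beta|$ at every site, and the decrease of $2C_1Q$ compensates for this. Hence every $a_x$ drops by at least $\theta/(4j_*)$.

The profile changes on at most $Cb_0$ sites. By \eqref{change} and \eqref{lsi}, at each of these sites $h_x$ increases by at most $C(1+\sqrt{h_x})$. By Young's inequality, $\Hcal$ increases by at most $Cb_0j_*$. The total over all collisions is at most
\[
Cb_0j_*^2\le C'\s(N/\s)^{3/4}=o(N).
\]

\smallskip\noindent\emph{Observations.}
The observations at $t_k$ change the conditional law, but not $a$ or $\Ub$. Let $\iota$ be their outcome, which takes at most $2^n$ values. The expected increase of $h_x$ is the conditional mutual information $I(\iota;\omega_x|\Gcal_{x+1})\ge0$. By the chain rule, these quantities sum to $I(\iota;\omega)\le n\log2$. In particular, the conditional laws have finite entropy, and the expected increase of $\Hcal$ is at most $2n\log2$. The total over all $t_k$ is $o(N)$.

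\smallskip
Before the first observation, \eqref{triangle} gives $\Hcal\le4H(\mu^N_0|\nu^N[U^0])+C\delta N$. Adding the jumps to the estimates of Lemma \ref{lem-step} and taking expectations, we obtain \eqref{contraction}. \qed

\section{Proof of Proposition \ref{prop-main}}\label{sec-prop}

The change $(\xi,p,s,v)\mapsto(-\xi,-p,-s,-v)$ exchanges the two families and preserves $\Bcal+vY$. So we only consider $2$-fronts. For a shock, we write
\[
\e=|\alpha|=[p],\quad\lambda=\frac\e\theta,\quad c=\sqrt{\tau'(r_-)},\quad\gamma=\frac{\tau''(r_-)}{2c^2}>0,\quad\mathbf e=(-c,1).
\]
We take the neighborhood of $0$ so small that $\e\le\theta^2$, that is, $\lambda\le\theta$. Until $\theta$ is fixed, the constants $C$ do not depend on it.

\subsection{Properties of small viscous shocks}
A traveling wave of \eqref{visc} solves
\begin{equation}\label{ode}
\Zt'=-J(\Zt-Z_-)-s(\Ut-U_-),\qquad Z_-=\nabla\eta(U_-).
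\end{equation}
At $s=c$, the linearization at $Z_-$ is symmetric, with kernel $\RR\mathbf e$ and second eigenvalue $-(c+1/c)$. By the center manifold construction of Majda--Pego \cite{MP}, for small $\e$ the two end states lie on a smooth invariant curve, whose tangent between them is $\mathbf e+O(\e)$. We parametrize this curve by $y=(\tilde p-p_-)/\e$. The scalar product of \eqref{ode} with $\mathbf e$ is then an equation for $y$. Its right-hand side vanishes at $y=0$ and $y=1$, and has second derivative $-2\gamma\e^2(1+O(\e))$. Hence the viscous shock, normalized by $y(0)=1/2$, satisfies
\begin{equation}\label{profile}
y'=\frac{\gamma\e}{1+c^2}(1+O(\e))\,y(1-y),\qquad\Zt'=\e y'(\mathbf e+O(\e)),\qquad s=c+O(\e).
\end{equation}
Differentiating \eqref{ode}, we also get $|\Zt''|+|\Zt'''|\le C\e y'$.

\subsection{A nonlinear Poincar\'e type inequality}
We use the following result of Kang--Vasseur \cite[Proposition 3.3]{KV21}. In \cite[Proposition 5.1]{EEK}, the coefficient $1-\delta_1$ is improved to $0.9-\delta_1$. Any fixed margin suffices here.

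\begin{lemma}\label{lem-poin}
For every $C_2>0$ there is $\delta_1\in(0,1)$ such that, whenever $\int_0^1W^2dy\le C_2$ and $\sqrt{y(1-y)}\,W_y\in L^2(0,1)$,
\[
(1+\delta_1)\int_0^1W^2dy+\frac23\int_0^1W^3dy-(1-\delta_1)\int_0^1y(1-y)W_y^2\,dy\le\frac1{\delta_1}\Big(\int_0^1(W^2+2W)\,dy\Big)^2 .
\]
\end{lemma}

For a bounded function $z$ on $\RR$ with $z'\in L^2$, put
\[
G=\int_0^1|z|^2dy,\qquad D=\int_\RR|z'|^2d\xi .
\]
Large values of $z$ will be controlled by the inequality
\begin{equation}\label{L4}
\int_0^1|z|^4dy\le CG\,(G+D/\e).
\end{equation}
Like the localization lemmas of \cite[Section 4.1]{EEK}, it rests on the relation $y'\sim\e y(1-y)$. To prove it, let $f=|z|^2$. By Minkowski's inequality and \eqref{profile},
\[
\|f-f(\tfrac12)\|_{L^2(0,1)}\le\int_0^1\sqrt{\min(y,1-y)}\,|f_y|\,dy\le C\sqrt{GD/\e}.
\]
The square of the left-hand side is at least $\int f^2dy-G^2$, which gives \eqref{L4}.

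\subsection{Contraction around the exact profile}

\begin{lemma}\label{lem-exact}
There exist $M>c_0$ and $c_1>0$ such that the following holds if $\theta$ is small. Let $\Zt$ be the viscous shock, and let $a=a_0+\lambda y$ with $a_0\in[1,1+\theta]$. Put $\Gamma(Y)=\max(c_0Y,-MY)$. Then the functionals \eqref{YB}, taken over $\RR$, satisfy
\[
\Bcal\le\tfrac12\Gamma(Y)-c_1D
\]
for every bounded $z$ with $z'\in L^2$.
\end{lemma}
\begin{proof}
Let $\tau(r|\tilde r)=\tau(r)-\tau(\tilde r)-\tau'(\tilde r)(r-\tilde r)$. Since $J\Zt'+\Zt''=-s\Ut'$, we have
\begin{equation}\label{Bexact}
\Bcal=\int_\RR\Big(-a'\big(s\eta(U|\Ut)+z^1z^2\big)-sa\tilde r'\tau(r|\tilde r)+\frac{|a'|^2}\theta|z|^2\Big)d\xi-(1-\theta)D .
\end{equation}
Both $\eta(U|\Ut)$ and $\tau(r|\tilde r)$ are $O(|z|^2)$, and $\eta(U|\Ut)\ge|z|^2/C$. Thus
\begin{equation}\label{crude}
\Bcal\le C\lambda G-\tfrac12D,\qquad -C\lambda G-C\e\sqrt G\le Y\le-\frac\lambda CG+C\e\sqrt G .
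\end{equation}

\smallskip\noindent\emph{Step 1: Large perturbations.}
By \eqref{crude}, there is $C_3$, independent of $\theta$, such that $G\ge C_3\theta^2$ implies $Y\le-\lambda G/C$. In this case the claim holds for a large $M$, which is also independent of $\theta$.

\smallskip\noindent\emph{Step 2: Expansion.}
Assume now that $G\le C_3\theta^2$. Then \eqref{crude} and \eqref{L4} give
\begin{equation}\label{small}
|Y|\le C\e\theta,\qquad\lambda\int_0^1|z|^4dy\le C\theta(\e G+D).
\end{equation}
Put
\[
\phi=\frac{\mathbf e\cdot z}{1+c^2},\qquad\chi=z^2+\frac{z^1}c,\qquad G^\perp=\int_0^1|\chi|^2dy,
\]
so that $z=\phi\,\mathbf e+O(|\chi|)$. With $\tilde c^2=\tau'(\tilde r)$, Taylor's formula gives
\[
\eta(U|\Ut)=\frac{(z^2)^2}2+\frac{(z^1)^2}{2\tilde c^2}-\frac{\tau''(\tilde r)}{3\tilde c^6}(z^1)^3+O(|z|^4).
\]
This expansion and the following ones hold for all $z\in\RR^2$, because the expanded functions grow at most quadratically. Using \eqref{profile}, we find
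\begin{align*}
-s\eta(U|\Ut)-z^1z^2&=-\frac c2|\chi|^2-\frac{2\gamma}3\phi^3+O\big(\e|z|^2+|\chi||z|^2+|z|^4\big),\\
-sa\tilde r'\tau(r|\tilde r)&=\e y'\Big(\gamma\phi^2+O\big(\theta|z|^2+|\chi||z|+|z|^3\big)\Big),\\
\eta(U|\Ut)&=\phi^2+O\big(\e|z|^2+|\chi||z|+|z|^3\big),\\
a\Zt'\cdot(U-\Ut)&=\e y'\Big(2\phi+O\big(\theta|z|+|\chi|+|z|^2\big)\Big).
\end{align*}
Let $W=-\phi/\theta$. Then $\int W^2dy\le C_2$, with $C_2$ independent of $\theta$. This fixes $\delta_1$ in Lemma \ref{lem-poin}.

We insert the first two expansions in \eqref{Bexact}. The terms containing $\chi$ are handled by Young's inequality. For the others, we use \eqref{small} together with $\e|z|^3\le\e\theta|z|^2+\lambda|z|^4$ and $|a'|^2/\theta\le C\theta\e y'$. This gives
\begin{equation}\label{Bexp}
\Bcal\le\gamma\e\theta^2\int_0^1\Big(W^2+\frac23W^3\Big)dy-\frac c4\lambda G^\perp-D+C\theta(\e G+D).
\end{equation}
Similarly, the last two expansions, the Cauchy--Schwarz inequality and \eqref{small} give
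\[
\Big|Y+\e\theta\int_0^1(W^2+2W)\,dy\Big|^2\le C\e^2G^\perp+C\e\theta^2(\e G+D).
\]
Hence
\begin{equation}\label{Yexp}
\e\theta^2\Big(\int_0^1(W^2+2W)\,dy\Big)^2\le\frac{2Y^2}\e+C\e G^\perp+C\theta^2(\e G+D).
\end{equation}
Finally, $|z'|^2\ge(1+c^2)|\phi'|^2$, and so \eqref{profile} yields
\begin{equation}\label{Dexp}
\gamma\e\theta^2\int_0^1y(1-y)W_y^2\,dy\le(1+C\e)D .
\end{equation}

\smallskip\noindent\emph{Step 3: Conclusion.}
Lemma \ref{lem-poin} and \eqref{Bexp}--\eqref{Dexp} imply
\[
\Bcal\le\frac{CY^2}{\delta_1\e}-\delta_1\gamma\e\int_0^1\phi^2dy-\delta_1D-\Big(\frac c4-\frac{C\theta}{\delta_1}\Big)\lambda G^\perp+\frac{C\theta}{\delta_1}(\e G+D).
\]
Since $G\le C\int\phi^2dy+CG^\perp$, the last term is absorbed if $\theta$ is small. By \eqref{small}, we are left with $\Bcal\le C\theta|Y|/\delta_1-\delta_1D/2$. We choose $\theta$ such that $C\theta/\delta_1\le c_0/2$.
\end{proof}

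\subsection{Proof of Proposition \ref{prop-main}}
Note that $\min_{v\in\Vcal_2}vY=-\Gamma(Y)$, and that Lemma \ref{lem-exact} remains true if $M$ is increased. Fix a smooth nondecreasing function $y_0$ that goes from $0$ to $1$ on $[-1,1]$. We call $\Zt=Z_-+[Z]y_0$ the \emph{straight layer}, where $[Z]=([\tau],[p])$.

\smallskip\noindent\emph{Step 1: Rarefactions.}
We use the straight layer. Since $[\tau]=-s[p]$, the terms containing the momentum cancel:
\[
s\Zt'\cdot(U-\Ut)+J\Zt'\cdot z=-\alpha y_0'\,\big(\tau(r)-\tau(\tilde r)-s^2(r-\tilde r)\big).
\]
The convex function $\tau(r)-s^2r$ has its global minimum at $\hat r$, and $|\hat r-\tilde r|\le C\alpha$. So the right-hand side is at most $C\alpha^3y_0'$. Moreover,
\[
\int a\Zt''\cdot z\,d\xi=-\int a\Zt'\cdot z'\,d\xi\le\frac12\int|z'|^2d\xi+C\alpha^2 .
\]
This proves (2), for any $R\ge3$.

\smallskip\noindent\emph{Step 2: Very weak shocks.}
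We use the straight layer again, with $y=y_0$. Let $G=\int y_0'|z|^2d\xi$ and $D=\int_{-R}^R|z'|^2d\xi$. We integrate the term in $\Zt''$ by parts. If $M$ is large enough, we get
\[
\Bcal-\Gamma(Y)\le\Bcal+MY\le-2\lambda G-\tfrac12D+C\e\sqrt G+C\e^2\le C\e-\e(G+D).
\]
Since $\int_{-R}^R|z|^2d\xi\le CR^2(G+D)$, this proves \eqref{shockest} for $\e\le\e_1\coloneqq\kappa/C$ and any $R\ge3$, with $\kappa'$ depending on $R$.

\smallskip\noindent\emph{Step 3: The other shocks.}
Let $\e>\e_1$. In this step the constants may depend on $\e_1$ and $\theta$, but not on $R$. By \eqref{crude}, $G\le C(1+\Gamma(Y))$. So Lemma \ref{lem-exact} implies that, for every sufficiently small $\kappa_1>0$,
\begin{equation}\label{slack}
\Bcal-\Gamma(Y)\le C\kappa_1-\kappa_1(G+D).
\end{equation}
We fix $\kappa_1$ with $C\kappa_1\le\kappa/2$.

Let $\beta_R$ be a smooth even cutoff, nonincreasing in $|\xi|$, equal to $1$ for $|\xi|\le R-2$ and to $0$ for $|\xi|\ge R-1$, with derivatives bounded uniformly in $R$. On $\pm\xi>0$, we replace each of $f=\Zt$ and $f=y$ by $\beta_Rf+(1-\beta_R)f(\pm\infty)$. The new function $y$ is still monotone, and the bounds on the variations and the derivatives follow from \eqref{profile}. Let $Y_R$ and $\Bcal_R$ be the functionals of the new layer.

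Given $z\in H^1(-R,R)$, extend it to $\RR$ by its boundary values. By \eqref{profile}, the viscous shock and its derivatives converge exponentially at $\pm\infty$. Therefore
\[
|\Bcal_R-\Bcal|+|\Gamma(Y_R)-\Gamma(Y)|\le Ce^{-R/C}\big(1+\sup|z|^2\big),\qquad\sup|z|^2\le CR\,(G+D).
\]
For large $R$, \eqref{slack} now gives $\Bcal_R-\Gamma(Y_R)\le\kappa-\kappa_1(G+D)/2$. This implies \eqref{shockest}. \qed

\section{Proof of Theorem \ref{thm-hydro}}

\subsection{Uniform estimates in $N$}
Fix $T>0$. We apply Theorem \ref{thm-main} with $\delta=\delta_N$, where $\delta_N\to0$ so slowly that $N\ge N_0(\delta_N)$. Writing $H(t)=H(\mu_t|\nu[\Ub(t)])$, we get
\begin{equation}\label{unif}
\sup_{t\le NT}\EE H(t)+\s\,\EE\int_0^{NT}\DD\,dt=o(N).
\end{equation}
Let $\psi_N$ be the rescaled profiles. By part (1) of Theorem \ref{thm-main} and Helly's theorem, their laws are tight in the Skorokhod space $D([0,T];L^1(\RR))$. Let $\psi$ be a limit in law along a subsequence. Almost surely, $\psi$ is Lipschitz in time with values in $L^1$, with a deterministic Lipschitz constant. Moreover, $\TV\psi(t)\le C_0\e_0$ and $\psi(0)=U^0$. We verify the remaining hypotheses of (U).

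\subsection{Conservation laws}
Let $\varphi\in C_c^\infty((0,T)\times\RR)$, and apply It\^o's formula to $N^{-1}\sum_x\varphi(t/N,x/N)\,\omega_x(t)$ on $[0,NT]$. The martingale part has variance $O(\s/N^2)$. In the other terms, we sum by parts. By \eqref{conc}, applied to $\mu_t$, and by \eqref{unif}, we may then replace $\omega_x$ by $\Ub_x$ and $\hat Z_x$ by $\Zb_x$, with an error that tends to zero in mean. The viscous term becomes $O(\s/N)$. Hence
\[
\iint\big(\varphi_t\,\psi_N-\varphi_x\,J\nabla\eta(\psi_N)\big)\,dx\,dt\longrightarrow0\qquad\text{in probability.}
\]
So $\psi$ is almost surely a weak solution of \eqref{psys}.

\subsection{Entropy inequality}
Let $\varphi\in C_c^\infty(\RR)$ be nonnegative and unimodal. Then $\Lambda_h=\{x:\varphi(x/N)>h\}$ is an interval of sites for each $h>0$. We use a superscript $\circ$ for quantities taken relative to the equilibrium $\nu[0]$. Thus $g^\circ_x=\Zb_x+g_x$. Define
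\[
S(t)=\int_0^\infty H^\circ_{\Lambda_h}(\mu_t)\,dh .
\]
By \eqref{change}, \eqref{lsi} and \eqref{unif},
\begin{equation}\label{Sapprox}
\sup_{t\le T}\EE\Big|\frac{S(Nt)}N-\int\varphi\,\eta(\psi_N(t))\,dx\Big|\longrightarrow0 .
\end{equation}
Each binary observation raises the expected entropy of any marginal by at most $\log2$, and there are $o(N)$ observations. In particular, since $H(\mu_0^N|\nu[0])\le CN$, Lemma \ref{lem-evol} for the whole chain gives
\begin{equation}\label{D0}
\s\,\EE\int_0^{NT}\DD^\circ\,dt\le CN .
\end{equation}

Put $k_x=\|z_x\|+e_x$. In the sums below, $|x|\le CN$. Divide these sites into residue classes modulo $\ell$. Within one class, the variables $\sqrt\ell\,z_x$ are independent and uniformly sub-Gaussian under $\nu[\Ub]$. So the entropy inequality gives $\sum_x\|z_x\|^2\le C(H+N/\ell)$. We also have $\sum_xe_x^2\le C(N/\ell+\ell^2\DD)$. Therefore, by \eqref{unif},
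\begin{equation}\label{k}
\EE\int_0^{NT}\sum_xk_x^2\,dt=o(N^2).
\end{equation}

We apply Lemma \ref{lem-evol} with the reference $\nu[0]$ to each $\Lambda_h$, and drop the interior dissipation. At either endpoint $x$ of $\Lambda_h$, \eqref{loc2} gives $\|\av{g^\circ_x|\omega_{\Lambda_h}}-\Zb_x\|\le Ck_x$. Each site is an endpoint for a set of levels $h$ of measure at most $C/N$. Since $q(\Ub_x)=-\Zb^1_x\Zb^2_x$, we obtain between observations
\[
\frac{dS}{dt}\le\int\varphi'\,q\big(\psi_N(t/N)\big)\,dx+\frac CN+\frac CN\sum_x\Big(k_x+k_x^2+\s\sqrt{D^\circ_{x-1}+D^\circ_x}\,(1+k_x)\Big).
\]
By \eqref{D0} and \eqref{k}, the expected time integral of the last two terms is at most $o(N)+C\sqrt{\s N}=o(N)$.

Now define
\[
\Phi(t)=\int\varphi\,\eta(\psi(t))\,dx-\int_0^t\!\!\int\varphi'\,q(\psi)\,dx\,dt' .
\]
Let $t_1<t_2$, and let $\Theta\ge0$ be a bounded continuous function of the values of a path at finitely many times in $[0,t_1]$. The variable $\Theta(\psi_N)$ is $\Fcal_{Nt_1}$-measurable. We multiply the increment of $S$ between $Nt_1$ and $Nt_2$ by it, take expectations, and use \eqref{Sapprox}. In the limit,
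\[
\EE\big[\Theta(\psi)\,(\Phi(t_2)-\Phi(t_1))\big]\le0 .
\]
So $\Phi$ is a supermartingale with uniformly Lipschitz paths. Along a partition of $[t_1,t_2]$, the martingale part of its Doob decomposition has variance at most a constant times the mesh. Refining the partition, we see that $\Phi$ is almost surely nonincreasing. We apply this to the rational translates and dilates of a fixed mollifier $\varphi$, and conclude that $\eta(\psi)_t+q(\psi)_x\le0$ almost surely.

\subsection{Conclusion}
If $\e_0$ is small enough, (U) shows that $\psi=U$ almost surely. The limit does not depend on the subsequence, and the $\psi_N$ are uniformly bounded with uniformly bounded supports. Hence $\EE\|\psi_N(t)-U(t)\|_{L^2}^2\to0$ for each $t\le T$. Since $\mu^N_{Nt}=\EE\,\mu_{Nt}$, the convexity of the entropy and \eqref{triangle} give
\[
H\big(\mu^N_{Nt}\big|\nu^N[U(t)]\big)\le2\,\EE H(Nt)+CN\,\EE\|\psi_N(t)-U(t)\|^2_{L^2}=o(N).
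\]
As $T$ is arbitrary, this proves \eqref{conclusion}. The convergence in mean square follows from \eqref{conc}. \qed

\appendix

\section{Proof of Lemma \ref{lem-evol}}\label{app-evol}

The equation \eqref{chain} has a Lipschitz drift and a constant, nondegenerate diffusion matrix. For an initial law of finite relative entropy, the second moments of $\mu_t$ are therefore locally bounded, and its Fisher information is locally integrable in time \cite[Section 7.4]{BKRS}. Let $G$ be a smooth test function. We use \eqref{ibp} to remove the second derivatives from the generator. Since $\Jcal$ is antisymmetric on sequences that vanish at $\pm(L+1)$, \eqref{ibp} also gives $\sum_x\av{(\Jcal(\zeta-g))_x\cdot\nabla_{\omega_x}G}=0$. Hence
\[
\frac d{dt}\av G=\sum_x\big\langle\big((\Jcal+\s\Delta)(\Zb+g)\big)_x\cdot\nabla_{\omega_x}G\big\rangle .
\]
Thus the Lebesgue density $f$ of the marginal on $\Lambda$ solves a continuity equation $f_t+\operatorname{div}(fw)=0$. Its velocity $w$ is the conditional expectation of $(\Jcal+\s\Delta)(\Zb+g)$ given $\omega_\Lambda$. Both $w$ and $\nabla\log f$ belong to $L^2(f\,d\omega\,dt)$. In this situation $\int f\log f$ is absolutely continuous, with derivative $\int w\cdot\nabla f$ \cite[Chapter 10]{AGS}. The logarithmic gradient of the marginal relative to $\nu[\Ub]$ is $g^\Lambda$. Taking into account the time dependence of the reference measure, we get
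\[
\frac d{dt}H_\Lambda=\sum_{x\in\Lambda}\Big(\big\langle\big((\Jcal+\s\Delta)(\Zb+g)\big)_x\cdot g_x^\Lambda\big\rangle-\partial_t\Zb_x\cdot\av{\omega_x-\Ub_x}\Big).
\]
Since $\av{g_x^\Lambda}=\av{\zeta_x}$, the terms in $\Zb$ give $\sum\Lcal_x$. In the other terms we may replace $g$ by $g^\Lambda$. The sum involving $\Jcal$ telescopes, and we sum the one involving $\Delta$ by parts. \qed

\section{Proof of Lemma \ref{lem-count}}\label{app-count}

The argument is a quantitative form of the classical observation that interactions cannot accumulate in front tracking for $2\times2$ systems, cf.\ \cite{BC}. We stop the construction at time $NT$ or at the $j_*$-th collision, whichever comes first. There are at most $n$ splittings, so it suffices to bound the number of collisions in a period without splitting. In such a period we number the fronts from left to right. A collision makes the left one of the two fronts a $1$-front and the right one a $2$-front.

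Call the difference between a gap and the threshold $b$ the \emph{excess} of the gap. An excess does not decrease at a collision, and it changes at a rate at most $C$ between collisions. After a collision, all excesses are at least $R\s$. So two successive collisions are at least $\s/C$ apart in time.

Consider $m$ consecutive fronts, during a time interval in which they do not collide with the other fronts. Let $F_m$ be the largest possible number of collisions among them, so that $F_1=0$. As long as one of the two extreme fronts has not collided, there are at most $F_{m-1}$ collisions. Once both have collided, the first front moves to the left and the last one moves to the right for the rest of the interval. At time $t$ after this moment, the excesses inside the group add up to at least $2c_0t$. So one of them is at least $2c_0t/n$, and this gap does not close during $[t,(1+1/C')t]$. During that time the group consists of two smaller groups that do not collide with each other, and there are at most $2F_{m-1}$ collisions.

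We can cover $[\s/C,NT]$ by $C'\log(N/\s)$ such intervals. Therefore
\[
F_m\le C'\log(N/\s)\,(F_{m-1}+1).
\]
The total number of collisions is thus at most $C'\log^n(N/\s)$. Since $N/\s\to\infty$, this is less than $j_*$ for large $N$. \qed

\end{document}
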